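\documentclass[reqno,oneside,a4paper,11pt]{amsart}
\usepackage[a4paper,hmargin=2.8cm,vmargin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\K}{\mathrm K}
\newcommand{\Ktop}{\mathrm K^{\mathrm{top}}}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}

\title[The K\"unneth formula and direct products of groups]{The K\"unneth formula and the Baum-Connes conjecture for direct products of groups}
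\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely generated group $H$ which satisfies the Baum-Connes conjecture, but for which the K\"unneth formula fails for $C_r^*(H)\otimes C_r^*(H)$. The direct product $H\times H$ violates the conjecture, and so does a central extension of $H$ by $\ZZ/2\ZZ$. Hence the Baum-Connes conjecture is stable neither under direct products nor under finite central extensions, and it is not a quasi-isometry invariant. The group is a non-split extension of a graphical small cancellation group by an elementary abelian $2$-group. Its expanders carry random holonomy, which hides them from $C_r^*(H)$ and cancels in the tensor square.
\end{abstract}

\maketitle

\section{Introduction}

A pair $(A,B)$ of $\mathrm C^*$-algebras satisfies the \emph{K\"unneth formula} if the external product $\alpha$ is part of an exact sequence
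\begin{equation}\label{eq:kunneth}
0\longrightarrow \K_*(A)\otimes \K_*(B)\stackrel{\alpha}{\longrightarrow}\K_*(A\otimes B)\longrightarrow\Tor(\K_*(A),\K_*(B))\longrightarrow 0 .
\end{equation}
Tensor products of $\mathrm C^*$-algebras are always minimal in this paper. Schochet \cite{Sch} established the formula when one factor lies in the bootstrap class. For group algebras the main tool is the Baum-Connes conjecture. A countable group $G$ \emph{satisfies the Baum-Connes conjecture} if the assembly map $\mu:\Ktop_*(G)\to\K_*(C_r^*(G))$ is bijective. Coefficients are trivial unless we say otherwise. Chabert, Echterhoff and Oyono-Oyono proved the following.

\begin{thm}\cite[Corollary 0.2]{CEO}\label{thm:CEO}
If a countable group $G$ satisfies the Baum-Connes conjecture with coefficients in every $\mathrm C^*$-algebra with trivial action, then $(C_r^*(G),B)$ satisfies the K\"unneth formula for every $B$.
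\end{thm}

B\"onicke and Dell'Aiera \cite{BD} extended this to crossed products by ample groupoids, and Mao \cite{Mao} to \'etale groupoids. All of these results assume the conjecture with coefficients, which fails for groups containing expanders \cite{HLS}. Expanders also obstruct the K\"unneth formula \cite{Oz}.

Suppose now that both factors are group algebras, so that their tensor product is $C_r^*(G_1\times G_2)$. Is the conjecture for $G_1$ and $G_2$ alone enough to give \eqref{eq:kunneth}, and does it pass to $G_1\times G_2$? The conjecture with all coefficients does pass to products \cite{CE,Oy}, and the conjecture without coefficients does so under a K\"unneth hypothesis \cite[Section 5]{CEO}. Meyer \cite{Me} gave a counterexample for one fixed non-trivial coefficient algebra. As far as we know, the question for trivial coefficients has remained open.

Two recent results are close to it. A preprint of OpenAI \cite{OAI}, refined by Yu \cite{Yu}, disproves the conjecture by means of a projection of irrational trace in a reduced group algebra. In the other direction, Alekseev and Finn-Sell \cite{AFS} found groups containing expanders which satisfy the conjecture. Neither decides the question, since we need a failure that appears in the product and in neither factor. We prove that such a failure exists.

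\begin{thm}\label{thm:main}
There is a finitely generated group $H$ with the following properties.
\begin{enumerate}
\item $H$ satisfies the Baum-Connes conjecture.
\item $C_r^*(H\times H)$ contains a projection of irrational canonical trace. The assembly map for $H\times H$ is not surjective, even rationally.
\item The pair $(C_r^*(H),C_r^*(H))$ does not satisfy the K\"unneth formula. The external product is not rationally surjective.
\item There is a central extension $1\to\ZZ/2\ZZ\to H^\sharp\to H\to1$ such that $C_r^*(H^\sharp)$ contains a projection of irrational canonical trace. The assembly map for $H^\sharp$ is not rationally surjective.
\end{enumerate}
\end{thm}

The groups $H$ and $H^\sharp$ are quasi-isometric, so the Baum-Connes conjecture is not a quasi-isometry invariant of finitely generated groups. The algebra $C_r^*(H)$ is not exact. We do not settle whether every exact $\mathrm C^*$-algebra satisfies the K\"unneth formula (see \cite{Wi}).

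We start from the idea of \cite{OAI}, in the form given in \cite{Yu}. Take a group $\Gamma$ containing expanders, and place lamps on its Cayley graph, constrained by a linear code on each expander. One codeword displays the edges of the expander. An element of the group ring reads the display and has an isolated eigenvalue on each displayed expander. In \cite{OAI,Yu} the group is a semidirect product of $\Gamma$ with the lamp module. We use a non-split extension instead, in which each non-zero codeword puts random signs on the edges of its expander. Random signs destroy the isolated eigenvalue, as in \cite{BL,MOP}. In $H\times H$ two copies of the same signs cancel, and the eigenvalue returns.

Most of the work goes into (1), where every element of the group ring has to be controlled. As in \cite{AFS}, we write $H$ as a limit of groups $H_m$ which satisfy the conjecture, and we compare reduced norms along the limit. There the comparison comes from rapid decay, which is not available for our groups. We obtain it by imposing codes of small rate on thick neighbourhoods of the expanders. This leaves so few lamp configurations that one choice of signs works for all of them.

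Section \ref{sec:prelim} collects the geometry we need, and Section \ref{sec:signs} treats random signs. In Section \ref{sec:lamps} we define the groups and choose the codes. Section \ref{sec:norm} contains the norm estimate, from which we deduce (1) in Section \ref{sec:BC}. The remaining statements are proved in Section \ref{sec:appl}.

\section{Preliminaries on small cancellation groups}\label{sec:prelim}

Put $d=10^4$ and $\lambda=1/100$. We write $N_r(Y)$ for the closed $r$-neighbourhood of a set $Y$ in a graph. The groups $C_1$ and $Z_1$ of finite chains and cycles, and the group $C^1$ of cochains, have coefficients in $\FF_2$. A labelling by $S$ orients each edge and assigns to it a letter of $S$, so that paths read words in $S^\pm=S\sqcup S^{-1}$.

\begin{lemma}\label{lem:graphs}
There are a finite set $S$ and connected bipartite $S$-labelled graphs $\Theta_1,\Theta_2,\dots$, with $n_i\to\infty$ vertices and girth $g_i\ge1000$, such that $\inf_i g_i/\log n_i>0$ and the following hold.
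\begin{enumerate}
\item All degrees are $d-1$ or $d$. The largest adjacency eigenvalue of $\Theta_i$ is at least $d-1$, and the others are at most $2\sqrt d+1$. The adjacency operator of a subgraph with $v$ vertices has norm at most $dv/n_i+2\sqrt d$.
\item For each $\delta>0$ there is $\kappa>0$ such that, for large $i$, every subgraph of $\Theta_i$ with $v\le\kappa n_i$ vertices has cycle rank at most $\delta v$.
\item The edges leaving a vertex have distinct labels. The label of a reduced path of length at least $\lambda g_i$ in $\Theta_i$ is the label of no other path in any $\Theta_j$.
\item For each $\ell$ and all large $i$, every word of length $\ell$ labels at most $2n_i(2d)^{-\ell}$ reduced paths in $\Theta_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
A random $d$-regular graph on $N$ vertices has the following properties with probability tending to one. Its non-trivial eigenvalues have modulus at most $2\sqrt d$ \cite{Fr}. Each ball of radius $r=\lfloor\frac15\log_{d-1}N\rfloor$ contains at most one cycle \cite[Lemma 2.1]{LS}. Finally, for each $\delta>0$ and a suitable $\kappa>0$, sets of $v\le\kappa N$ vertices span at most $(1+\delta)v$ edges \cite[Theorem 4.16]{HLW}. Choose a sequence of such graphs, diagonally in $\delta$.

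Cycles of length at most $r$ are pairwise disjoint. Delete one edge from each of them and pass to the bipartite double cover. The deleted edges form a matching, which gives (1). Components containing a cycle have more than $r$ vertices, and a double cover at most doubles the cycle rank. This gives (2). By (1) the graphs are connected expanders, so their diameter is $O(\log n_i)=O(g_i)$.

Osajda's theorem \cite{Os} now provides a labelling of a subsequence satisfying (3). Give each label a second coordinate, chosen independently and uniformly from $2d^2$ symbols. This preserves (3). For fixed $\ell$, the number of reduced paths with a prescribed word in the second coordinate has mean at most $n_i(2d)^{-\ell}$ and variance $O(n_i)$. Chebyshev's inequality and a diagonal choice give (4).
\end{proof}

For $I\subseteq\NN$ let $\Gamma_I$ be the group generated by $S$ subject to the labels of all closed paths in the $\Theta_i$, $i\in I$. Its Cayley graph $X_I$ is bipartite. With $\beta=2|S|+1$ we have $|N_r(Y)|\le\beta^r|Y|$ in $X_I$. A \emph{copy} is the image $P$ of a label-preserving map $\Theta_i\to X_I$ with $i\in I$, and we write $n_P=n_i$ and $g_P=g_i$. We use the following facts from graphical small cancellation theory \cite{Ol,Gr,GS}. The last one rests on Strebel's classification of bigons \cite{St}.

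\begin{enumerate}
\item[(a)] The maps $\Theta_i\to X_I$ are isometric embeddings with convex image. The group $\Gamma_I$ acts freely and transitively on the copies of $\Theta_i$. Distinct copies $P,Q$ share no reduced path of length at least $\lambda\min(g_P,g_Q)$.
\item[(b)] The presentation given by free bases of the groups $\pi_1(\Theta_i)$ is aspherical. In particular $\Gamma_I$ is torsion-free and $Z_1(X_I)=\bigoplus_PZ_1(P)$.
\item[(c)] If $I$ is finite, then $\Gamma_I$ is hyperbolic.
\item[(d)] Two geodesics $\alpha,\alpha'$ which meet exactly in their endpoints bound a \emph{ladder}. That is, there are times $0=t_0<\dots<t_p$ on $\alpha$ and $0=t_0'<\dots<t_p'$ on $\alpha'$, ending at the common endpoint, and paths from $\alpha(t_j)$ to $\alpha'(t_j')$, called rungs, with these properties. The first and last rungs are trivial. The \emph{sides} $\alpha[t_{j-1},t_j]$ and $\alpha'[t'_{j-1},t'_j]$ form, with the two adjacent rungs, a simple cycle $\Pi_j$ in a copy, called a \emph{face}. Each rung is shorter than $\lambda$ times the length of either adjacent face.
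\end{enumerate}
A side is geodesic, so its length is at most $|\Pi_j|/2$. Consequently each side has length at least $|\Pi_j|/3$.

Fix a \emph{root} $o\in X_I$. Joining every other vertex to one neighbour closer to $o$, we obtain a spanning tree. Let $\gamma_x$ be the geodesic from $x$ to $o$ in this tree. Let $e$ be an edge outside the tree, with endpoints $x,x'$ and $d(x,o)=d(x',o)+1$. We call $x$ the \emph{top} of $e$. The geodesics $\gamma_x$ and $e\gamma_{x'}$ bound a ladder until they meet, and then they coincide. Write $\Pi_e$ for the first face of this ladder and $P(e)$ for its copy.

\begin{lemma}\label{lem:short}
Let $I\subseteq I'$ and suppose that $g_i\ge g$ for all $i\in I'\setminus I$. Then every loop of length less than $g/2$ in $X_{I'}$ lifts to a loop in $X_I$. In particular, the covering $X_I\to X_{I'}$ is an isomorphism on balls of radius less than $g/4-1$.
\end{lemma}

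\begin{proof}
Take the base point of the loop as the root. The loop is a product of conjugates of the boundaries of ladders whose two geodesics are shorter than $g/4$. All their faces are shorter than $g$, so they lie in copies of graphs $\Theta_i$ with $i\in I$.
\end{proof}

For $x$ in a copy $P$, let $\ell_P(x)$ be the length of the longest initial segment of $\gamma_x$ in $P$. Put
\[
D_P=\{x\in P:\ell_P(x)\ge g_P/4\}.
\]
The next lemma shows that thick neighbourhoods of copies are almost disjoint. Its constants depend neither on $I$ nor on the root.

\begin{lemma}\label{lem:directed}
\begin{enumerate}
\item The sets $D_P$ are pairwise disjoint. Both endpoints of an edge $e$ outside the tree lie in $D_{P(e)}$.
\item $|P\setminus D_P|\le 2^{-\lfloor g_P/20\rfloor}n_P$.
\item For every $r$, the following holds if $g_P$ is large enough. If $Q\neq P$ is a copy of the same graph, then $d(D_P,D_Q)>r$. If $Q\ne P$ is any copy, then $|Q\cap N_r(P)|\le\beta^r2^{-\lfloor g_P/20\rfloor}n_P$.
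\end{enumerate}
\end{lemma}

\begin{proof}
Write $g=g_P$. Disjointness follows from (a). The sides of $\Pi_e$ show that $\ell_{P(e)}$ is at least $g_{P(e)}/3$ at the top of $e$, and at least $g_{P(e)}/3-1$ at the other endpoint. This proves (1).

(2) Every vertex of $\Pi_e$ other than the top of $e$ is closer to $o$ than that top. So the edges of $\Pi_e$ outside the tree, apart from $e$, have strictly lower tops. By induction on the height, the cycles $\Pi_e$ span $Z_1(X_I)$. By (b), those with $P(e)=P$ span $Z_1(P)$. Expand a cycle of $P$ in terms of these and consider a term with highest top. This shows that every cycle of $P$ contains an edge $e$ with $P(e)=P$, and hence a vertex with $\ell_P\ge g/3$.

Let $y,y'\in P$ be adjacent, with $y\in D_P$. If they are joined by a tree edge, then $\ell_P(y')\ge\ell_P(y)-1$. Otherwise their edge $e$ has $P(e)=P$ by (1), and $\ell_P(y')\ge g/3-1$. Hence all vertices of $P$ within distance $g/20$ of a vertex with $\ell_P\ge g/3$ lie in $D_P$. It follows that the $t$-neighbourhood $Z_t$ of $P\setminus D_P$ in $P$ spans a forest for $t\le g/20$. At least $2|Z_t|$ edges of $P$ meet $Z_t$, and they all lie in the forest spanned by $Z_{t+1}$. Thus $|Z_{t+1}|\ge2|Z_t|$ as long as $t+1\le g/20$, which gives (2).

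(3) Suppose that $\gamma_x[t,t^*]\subseteq P$, where $4(t+1)\le g/20$ and $g/5\le t^*\le g/4$. We claim that $\gamma_{x'}[4(t+1),t^*-1]\subseteq P$ for every neighbour $x'$ of $x$. This is clear for a tree edge. Otherwise consider the ladder of the edge. Let $\alpha\supseteq\gamma_x$ and $\alpha'\supseteq\gamma_{x'}$ be its two geodesics, parametrised from the top and continued to $o$. Put $\tau=2(t+1)$. If they have met by time $\tau$, the claim follows.

If not, choose $j$ with $t_{j-1}\le\tau<t_j$. Either the second half of $\alpha[t_{j-1},t_j]$ lies in $P$, or this side contains $\alpha[\tau,t^*]$. So $\Pi_j$ shares with $P$ a path of length at least $\min(|\Pi_j|/6,\,g/10)$, and $\Pi_j\subseteq P$ by (a). The preceding rung has length at most $t_{j-1}$, so $t'_{j-1}\le2\tau$, while $t_j'\ge g/3$. This proves the claim.

Apply the claim $r$ times. If $g$ is large, then $\gamma_y$ runs in $P$ between the times $g/20$ and $g/5$ for every $y\in N_r(D_P)$. By (a), such a point $y$ cannot lie in $D_Q$ for another copy $Q$ of the same graph. For the last assertion take the root in $Q$. By convexity $\gamma_y\subseteq Q$ for all $y\in Q$, so $Q$ misses $N_r(D_P)$. Now use (2).
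\end{proof}

\section{Random signs}\label{sec:signs}

A \emph{block operator} on a set $Y$ is an operator $A=(A_{xy})$ on a direct sum $\bigoplus_{x\in Y}\mathcal H_x$ of Hilbert spaces. Its \emph{row sums} are the numbers $\sum_y\norm{A_{xy}}$. We begin with the usual localisation estimate.

\begin{lemma}\label{lem:IMS}
Let $A$ be a self-adjoint block operator on $Y$ with row sums at most $\Lambda$. Let $\mu_x$, $x\in Y$, be probability measures on a countable set, such that $\norm{\mu_x-\mu_y}_1\le\delta$ whenever $A_{xy}\neq0$. For a vector $\xi$ put $\xi_j(x)=\mu_x(j)^{1/2}\xi(x)$. Then $\sum_j\norm{\xi_j}^2=\norm\xi^2$ and
\[
\Big|\ip{A\xi}\xi-\sum_j\ip{A\xi_j}{\xi_j}\Big|\le\Lambda\delta\norm\xi^2 .
\]
\end{lemma}

\begin{proof}
The difference is the quadratic form with blocks $\frac12\norm{\mu_x^{1/2}-\mu_y^{1/2}}_2^2A_{xy}$. Apply the Schur test.
\end{proof}

Fix $r,k\in\NN$ and $\Lambda,\eps>0$. A self-adjoint block operator $A$ on $\Theta=\Theta_i$ is called \emph{locally contractive} if
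\begin{itemize}
\item $\dim\mathcal H_x\le k$, the row sums are at most $\Lambda$, and $A_{xy}=0$ for $d(x,y)>r$;
\item its compression to each ball of radius $g_i/10$ has norm at most $1$.
\end{itemize}
Write $[x,y]$ for the unique geodesic between points at distance less than $g_i/2$. For $\theta\in C^1(\Theta)$ let $A(\theta)$ be the operator with blocks $(-1)^{\theta([x,y])}A_{xy}$. Up to unitary equivalence it depends only on the cohomology class of $\theta$.

\begin{prop}\label{prop:signs}
There are constants $C,b>0$, depending only on $r,k,\Lambda,\eps$, such that the following holds for all large $i$. Let $A$ be locally contractive on $\Theta_i$, and put
\[
F(\theta)=\max\big\{\ip{(A(\theta)-1-\eps)\xi}{\xi}:\ \norm\xi\le1,\ \norm{\xi(x)}^2\le C/n_i\text{ for all }x\big\}.
\]
\begin{enumerate}
\item $A(\theta)\le1+2\eps+F(\theta)$ for every $\theta$.
\item If $\theta$ is uniformly distributed, then $F(\theta)>\eps$ with probability at most $e^{-bn_i}$.
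\end{enumerate}
\end{prop}

\begin{proof}
Write $n=n_i$ and $g=g_i$. A ball of radius $g/10$ is a tree, so the compression of $A(\theta)$ to it has norm at most $1$.

\emph{Step 1. There is $\kappa>0$ such that the compression of $A(\theta)$ to any set $Z$ with $|Z|\le\kappa n$ has norm at most $1+\eps$.}
Choose $\delta$ and $L$ with $\Lambda r(2\delta+1/L)\le\eps$. By Lemma \ref{lem:graphs}(2), if $\kappa$ is small then any $v\ge2$ vertices of $N_r(Z)$ span at most $(1+2\delta)(v-1)$ edges. By Edmonds' description of the forest polytope \cite{Ed}, there is a random forest in $N_r(Z)$ containing each edge with probability $1/(1+2\delta)$. Root its trees and cut them at a random residue class of levels modulo $L$. We obtain a random partition into sets of radius at most $L$. It separates two points of $Z$ at distance at most $r$ with probability at most $r(2\delta+1/L)$. The average of the corresponding block diagonal compressions has norm at most $1$. By the Schur test it is within $\eps$ of the compression to $Z$.

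\emph{Step 2. Proof of} (1).
Choose $L$ with $2\Lambda r/L\le\eps$, and put $C=d^{L+1}/\kappa$. For a unit vector $\xi$ let $Z=\{x:\norm{\xi(x)}^2>C/n\}$, so that $|N_L(Z)|\le\kappa n$. Apply Lemma \ref{lem:IMS} with $\mu_x=(\chi(x),1-\chi(x))$, where $\chi(x)=\max(0,1-d(x,Z)/L)$. Step 1 applies to the first piece of $\xi$, and the second piece competes in the definition of $F(\theta)$. Hence $\ip{(A(\theta)-1-\eps)\xi}\xi\le\eps+F(\theta)$.

\emph{Step 3. The probability that $\norm{A(\theta)}>1+\eps$ tends to $0$, uniformly in $A$.}
Put $q=\lceil(\log n)^2\rceil$ and fix $x_0\in\Theta$. A \emph{state} is a pair $(x,z)$, where $z\in C_1(\Theta)$ has at most $3qr$ edges and $\partial z=\delta_x+\delta_{x_0}$. Let $\hat A$ be the block operator on the states with at most $2qr$ edges whose block between $(x,z)$ and $(y,z+[x,y])$ is $A_{xy}$. Averaging over $\theta$ keeps exactly the walks whose chain is zero. So the mean of the $(x_0,x_0)$ block of $A(\theta)^{2q}$ is the diagonal block of $\hat A^{2q}$ at $(x_0,0)$. We show that $\norm{\hat A}\le1+\eps/2$.

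Fix a large $L$ and a geodesic of length $L$ starting at $x_0$. For a state $v=(x,z)$, let $Z(v)$ consist of the vertices of this geodesic and those of $z$. For each $w\in Z(v)$ with $d(x,w)\le g/20$, let $f_v$ have mass $e^{-d(x,w)/L}$ at the pair $(w,z+[x,w])$. Since $z$ contains a path from $x$ to $x_0$, the set $Z(v)$ has at least $t+1$ points within distance $t$ of $x$, for all $t\le L$. Hence $\norm{f_v}_1\ge L/e$.

Let $v'$ arise from $v$ by moving $x$ along one edge and adding that edge to $z$. The sets $Z(v)$ and $Z(v')$ differ in at most two points. Moreover $|Z(v)|e^{-g/(20L)}\to0$, because $|Z(v)|=O((\log n)^2)$. Therefore
\[
\norm{f_v-f_{v'}}_1\le\tfrac2L\norm{f_v}_1+3
\]
for large $i$, and the probability measures $\mu_v=f_v/\norm{f_v}_1$ vary by at most $21/L$ under such a move. The states whose measure charges a given pair $(w,y)$ lie in the set $\{(x,y+[w,x]):d(w,x)\le g/20\}$. On that set $\hat A$ is a compression of $A$ to a ball. Lemma \ref{lem:IMS} now gives $\norm{\hat A}\le1+21\Lambda r/L\le1+\eps/2$ for large $L$.

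Thus the mean of $\Tr A(\theta)^{2q}$ is at most $kn(1+\eps/2)^{2q}$, and Markov's inequality completes this step.

\emph{Step 4. Proof of} (2).
We have $0\le F\le\Lambda$, and $F(\theta)=0$ if $\norm{A(\theta)}\le1+\eps$. So the mean of $F$ is at most $\eps/2$ for large $i$. Changing $\theta$ on one edge changes $F$ by at most $4\Lambda d^{r+1}C/n$, and there are at most $dn$ edges. McDiarmid's bounded differences inequality \cite{McD} gives (2).
\end{proof}

\section{Extensions by lamp modules}\label{sec:lamps}

Let $\mathcal J$ be the set of subsets of $S^\pm$ with $d-1$ or $d$ elements. Fix a finite-dimensional space $E=\FF_2^{\dim E}$ with $|\mathcal J|\le2^{-40}|E|$, and distinct non-zero vectors $v_J\in E$ for $J\in\mathcal J$. We call these vectors \emph{valid}. Put $\mathcal L(v_J)=J$, and $\mathcal L(v)=\emptyset$ if $v$ is not valid. For a copy $P$ define $w_P\in E^P$ by $w_P(x)=v_{J(x)}$, where $J(x)$ is the set of labels of the edges of $P$ leaving $x$.

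For a set $Y$ let $M(Y)$ be the space of finitely supported functions $Y\to E$. It is paired with $E^Y$ by $\ip\omega u=\sum_x\omega(x)\cdot u(x)$. For $X=X_I$ consider the group
\[
\hat H(X)=\{(u,z,g)\in(M(X)\oplus C_1(X))\rtimes\Gamma_I:\ \partial z=\delta_1+\delta_g\}.
\]
It is an extension of $\Gamma_I$ by $M(X)\oplus Z_1(X)$. It is generated by $E=M(\{1\})$ and the elements $u_s=(0,[1,s],s)$, $s\in S^\pm$, which satisfy $u_{s^{-1}}=u_s^{-1}$. Pushing forward along the coverings $X_I\to X_{I'}$ gives surjections between these groups. Put $H_0=\hat H(X_\emptyset)$. Every pair $(\omega,\sigma)\in E^X\times C^1(X)$ defines a unitary representation of $\hat H(X)$ on $\ell^2(X)$ by
\begin{equation}\label{eq:pi}
(\pi_{\omega,\sigma}(u,z,g)\xi)(x)=(-1)^{\ip\omega{xu}+\sigma(xz)}\xi(xg).
\end{equation}

\begin{defi}
A \emph{stage of length $m$} consists of indices $i_1<\dots<i_m$ and the following data for each $j\le m$. Write $X_j$ and $\Gamma_j$ for the graph and the group given by $\{i_1,\dots,i_j\}$, and fix a copy $P_j\subseteq X_j$ of $\Theta_{i_j}$. The data are a radius $\rho_j\ge1$, a subspace $R_j\subseteq M(N_j)$ and a linear map $\varphi_j:Z_1(P_j)\to M(N_j)$, where $N_j=N_{\rho_j}(P_j)$.
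\end{defi}

Let $X=X_I$ with $i_1,\dots,i_m\in I$. A copy of $\Theta_{i_j}$ has \emph{level} $j$. Pushing forward and translating, we obtain $R_Q\subseteq M(X)$ and $\varphi_Q:Z_1(Q)\to M(X)$ for each copy $Q$ of level at most $m$. Let $W_m(X)$ be the sum of the spaces $R_Q$. A pair $(\omega,\sigma)$ is \emph{$m$-admissible} if, for all these $Q$,
\[
\ip\omega{R_Q}=0\qquad\text{and}\qquad\sigma(z)=\ip\omega{\varphi_Q(z)}\quad\text{for all }z\in Z_1(Q).
\]

Define $H_m=\hat H(X_m)/J_m$, where $J_m$ is spanned by the elements $(r,0)$ with $r\in R_Q$ and $(\varphi_Q(z),z)$ with $z\in Z_1(Q)$. By (b) we have an extension
\[
1\longrightarrow V_m\longrightarrow H_m\longrightarrow\Gamma_m\longrightarrow1,\qquad V_m=M(X_m)/W_m(X_m).
\]
The dual group of $V_m$ is $\Omega_m=W_m(X_m)^\perp\subseteq E^{X_m}$. Each $\omega\in\Omega_m$ belongs to an $m$-admissible pair, in which $\sigma$ is unique up to a coboundary, and $\pi_{\omega,\sigma}$ is the representation of $H_m$ induced from the character $\omega$. The regular representation is the direct integral of these, and it weakly contains each of them because $V_m$ is abelian. So the norm in $C_r^*(H_m)$ of a matrix $a$ over $\CC[H_0]$ is
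\begin{equation}\label{eq:norm}
\norm a_m=\sup\{\norm{\pi_{\omega,\sigma}(a)}:(\omega,\sigma)\text{ is $m$-admissible on }X_m\}.
\end{equation}
The canonical trace is $\int_{\Omega_m}\ip{\pi_{\omega,\sigma}(\,\cdot\,)\delta_1}{\delta_1}\,d\omega$.

The relations at different levels overlap heavily. We control them by the following isoperimetric condition.

\begin{defi}
A stage of length $m$ is \emph{expanding} if there is a constant $C_m$ with the following property. Let $I'$ be any set of sufficiently large indices, let $X=X_{\{i_1,\dots,i_m\}\cup I'}$, and let $Y$ be empty or a copy of some $\Theta_i$ with $i\in I'$. Then every finite sum $u=\sum_Qr_Q$, with $r_Q\in R_Q$ and $Q$ of level at most $m$, satisfies
\begin{equation}\label{eq:expanding}
\#\{Q:r_Q\neq0\}\le C_m\,|\supp u\setminus Y|.
\end{equation}
\end{defi}

The stage of length $0$ is expanding.

\begin{prop}\label{prop:codes}
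Consider an expanding stage of length $m$, a radius $\rho\ge1$, a number $0<\kappa<1/2$ and a finite set $B\subseteq H_m$. For every sufficiently large $i$ put $i_{m+1}=i$, $\rho_{m+1}=\rho$, $n=n_i$, $P=P_{m+1}$ and $N=N_{m+1}$. There are subspaces $R_{m+1}\subseteq M(N)$ and $\mathcal C\subseteq E^N$, with $\dim\mathcal C=\lceil\kappa n\rceil$, such that the following hold for every choice of $\varphi_{m+1}$.
\begin{enumerate}
\item There is $\tilde w\in\mathcal C$ with $\tilde w|_P=w_P$. Every other element of $\mathcal C$ is valid at no more than $n/20$ vertices of $P$.
\item The new stage is expanding.
\item The restrictions to $N$ of the elements of $\Omega_{m+1}$ are exactly the elements of $\mathcal C$.
\item The map $H_m\to H_{m+1}$ is injective on $B$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $b$ bound the cardinality and the diameter of $N_{\rho_j}(Q)$ for all copies $Q$ of level $j\le m$. Choose $\eta>0$ with $(e^2|E|\beta/\eta)^\eta\le2^{\kappa/2}$. Then choose $\rho'\ge\rho$ with
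\begin{equation}\label{eq:harmonic}
\eta\sum_{t=\rho}^{\rho'}\frac1t\ \ge\ 3b^2\beta^\rho C_m+1 .
\end{equation}
These constants do not depend on $i$.

\emph{Step 1. The code.}
Put $W=W_m(X_{m+1})$, and let $\mathcal A\subseteq E^N$ be the set of restrictions of elements of $W^\perp$. By \eqref{eq:expanding} with $Y=P$ we have $M(P)\cap W=0$. So the restriction map $\mathcal A\to E^P$ is onto, and we can choose $\tilde w\in\mathcal A$ extending $w_P$. Let $\mathcal C$ be spanned by $\tilde w$ and $\lceil\kappa n\rceil-1$ independent uniformly distributed elements of $\mathcal A$.

A linear combination involving at least one of the random elements is uniformly distributed on $P$. The probability that it vanishes on $P$, or is valid at more than $n/20$ vertices of $P$, is at most $2\cdot2^{-n}$. So with probability tending to one, $\mathcal C$ has the stated dimension and satisfies (1).

Call $v\in M(X_{m+1})$ \emph{light} if, for some $t$ with $\rho\le t\le\rho'$, it is supported on at most $\eta n/t$ points of $N_t(P)$. The number of light vectors is at most
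\[
\sum_{t=\rho}^{\rho'}\big(e|E|\beta^tt/\eta\big)^{\eta n/t}\le\rho'\,2^{\kappa n/2}.
\]
If a light vector is congruent modulo $W$ to an element of $M(N)\setminus W$, it defines a non-zero linear functional on $\mathcal A$. This functional vanishes on $\mathcal C$ with probability at most $2^{1-\kappa n}$. We may therefore fix $\mathcal C$ so that none of these functionals vanishes on it. Let $R_{m+1}$ be a complement of $M(N)\cap W$ in the annihilator $\mathcal C^\perp\subseteq M(N)$. Then
\begin{equation}\label{eq:light}
\text{no non-zero element of $R_{m+1}$ is congruent modulo $W$ to a light vector.}
\end{equation}

\emph{Step 2. The main inequality.}
Let $X=X_{\{i_1,\dots,i_{m+1}\}\cup I'}$, where the indices in $I'$ are so large that $X_{m+1}\to X$ is an isomorphism on $N_{\rho'+b+1}(P)$. Consider a finite sum
\[
u=\sum_{Q\in\mathcal F}r_Q+\sum_{Q'\in\mathcal F'}r_{Q'}
\]
of non-zero elements $r_Q\in R_Q$ and $r_{Q'}\in R_{Q'}$. Here $\mathcal F$ consists of copies of level $m+1$, and $\mathcal F'$ of copies of lower level. Let $Y$ be empty, or a copy of some $\Theta_j$ with $j\in I'$, or the set $N_\rho(Q_0)$ for a copy $Q_0\notin\mathcal F$ of level $m+1$. We claim that
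\begin{equation}\label{eq:main}
|\supp u\setminus Y|\ge\frac{n|\mathcal F|}{2\rho'} .
\end{equation}

We may assume that $\mathcal F\ne\emptyset$ and $|\supp u\setminus Y|\le n|\mathcal F|$. Apply \eqref{eq:expanding} to the sum over $\mathcal F'$, using the empty set in place of $Y$ in the third case. This gives $|\mathcal F'|\le3\beta^\rho C_mn|\mathcal F|$.

Let $\mathcal F^+$ be $\mathcal F\cup\{Q_0\}$ in the third case and $\mathcal F$ otherwise. For $Q\in\mathcal F$ let $O_Q$ be the set of points of $N_{\rho'}(Q)$ which lie in $Y$ or within distance $\rho'+b$ of another member of $\mathcal F^+$. Fix a root. By Lemma \ref{lem:directed}(3), a point of the second kind lies in $N_{\rho'}(Q\setminus D_Q)$, or else it lies in $N_{\rho'}(D_Q)\cap N_{\rho'+b}(Q_1\setminus D_{Q_1})$ for some $Q_1\in\mathcal F^+$. In the latter case the point determines $Q$. So Lemma \ref{lem:directed}(2) and (3) give $\sum_Q|O_Q|=o(n)|\mathcal F|$, uniformly in all choices. For large $i$ this is at most $n|\mathcal F|/(2\rho')$. The sets $N_{\rho'}(Q)\setminus O_Q$ are pairwise disjoint and miss $Y$.

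For $Q\in\mathcal F$ and $\rho\le t\le\rho'$, let $v_{Q,t}$ be the sum of $r_Q$ and of all $r_{Q'}$, $Q'\in\mathcal F'$, that are supported in $N_t(Q)$. This sum lifts to $X_{m+1}$, so $|\supp v_{Q,t}|>\eta n/t$ by \eqref{eq:light}. Let $x\in\supp v_{Q,t}\setminus O_Q$ and suppose that $u(x)=0$. Then $x$ lies in the support of some $r_{Q'}$, $Q'\in\mathcal F'$, which is not supported in $N_t(Q)$. For a given $Q'$ there are at most $b$ such points $x$. Each of them determines $Q$ and leaves at most $b$ values of $t$. Summing over $Q$ and $t$, we get
\[
\eta n|\mathcal F|\sum_{t=\rho}^{\rho'}\frac1t\ \le\ b^2|\mathcal F'|+\rho'\Big(\sum_Q|O_Q|+|\supp u\setminus Y|\Big).
\]
Together with \eqref{eq:harmonic} this proves \eqref{eq:main}.

\emph{Step 3. Conclusion.}
Inequality \eqref{eq:main} bounds $|\mathcal F|$ linearly in $|\supp u\setminus Y|$, and then \eqref{eq:expanding} does the same for $|\mathcal F'|$. This is (2).

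Let $u\in M(N)\cap W_{m+1}(X_{m+1})$. Subtract the term belonging to $P$ and apply \eqref{eq:main} with $Y=N$. No other copy of level $m+1$ can occur, so $u\in R_{m+1}+(M(N)\cap W)=\mathcal C^\perp$. The reverse inclusion is clear, and (3) follows by duality.

For (4) we show that a fixed non-trivial $h\in H_m$ survives in $H_{m+1}$ when $i$ is large. If $h\notin V_m$, this follows from Lemma \ref{lem:short}. Otherwise represent $h$ by $u\in M(X_m)$, and suppose that the image of $u$ lies in $W_{m+1}(X_{m+1})$. By \eqref{eq:main}, for large $n$ it is a sum of terms of level at most $m$. By \eqref{eq:expanding} there are at most $C_m|\supp u|$ of them. The terms not connected to the support of $u$ by a chain of overlapping supports add up to zero, and we discard them. The others lie within a distance of that support which is independent of $i$. For large $i$ they lift to $X_m$, so $u\in W_m(X_m)$. This contradicts $h\ne1$.
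\end{proof}

\section{Continuity of the reduced norm}\label{sec:norm}

We can now choose the holonomy $\varphi_{m+1}$. The result is the main estimate of the paper.

\begin{thm}\label{thm:norm}
Consider an expanding stage of length $m$, a finite set $\mathcal S$ of matrices over $\CC[H_0]$, a finite set $B\subseteq H_m$ and $\eps_0>0$. There are $\rho$ and $\kappa$ such that, for all large $i$, the map $\varphi_{m+1}$ in Proposition \ref{prop:codes} can be chosen with
\[
\norm a_{m+1}\le\norm a_m+\eps_0\qquad\text{for all }a\in\mathcal S.
\]
\end{thm}

\begin{proof}
Passing to a direct sum of rescaled elements $a^*a$, it suffices to treat one positive matrix $a$ with $\norm a_m\le1$, and to prove $\norm a_{m+1}\le1+5\eps$ for a given $\eps>0$. Suppose that $a$ is supported on words of length at most $r$ in the generators of $H_0$, and let $\Lambda$ be the sum of the norms of its coefficients. Each $\pi_{\omega,\sigma}(a)$ is a block operator with row sums at most $\Lambda$, whose blocks vanish at distance greater than $r$.

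Write $X=X_{m+1}$, $g=g_i$ and $n=n_i$. We call the copies of level $m+1$ \emph{new} and the others \emph{old}. An $m$-admissible pair on $X$ pulls back to an $m$-admissible pair on $X_m$. So for large $i$, Lemma \ref{lem:short} and \eqref{eq:norm} give the following.
\begin{equation}\label{eq:local}
\parbox{0.8\textwidth}{If $(\omega,\sigma)$ is $m$-admissible on $X$, the compression of $\pi_{\omega,\sigma}(a)$ to any ball of radius at most $g/5$ has norm at most $1$.}
\end{equation}

\emph{Step 1. Reduction to one new copy.}
We find $\rho_*$, independent of $i$, with the following property for large $i$. If $(\omega,\sigma)$ is $m$-admissible and the compression of $A=\pi_{\omega,\sigma}(a)$ to $N_{\rho_*}(Q)$ is at most $1+3\eps$ for every new copy $Q$, then $A\le1+5\eps$.

Let $\ell_0$ bound the lengths of the simple cycles in old copies. Hyperbolic groups are bi-exact \cite[Chapter 15]{BO}. So there is a map $\mu$ from $\Gamma_m$ to the finitely supported probability measures on $\Gamma_m$ such that $\norm{\mu(szt)-s\mu(z)}_1\to0$ as $z\to\infty$, for all fixed $s,t$. Choose $T$ so that this norm is at most $\eps/(\Lambda r)$ whenever $s\in S^\pm$, $|t|\le2\ell_0+1$ and $|z|\ge T$. Choose $L$ with $2\Lambda r/L\le\eps$, and put $\rho_*=T+r+L$.

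Let $\xi$ be a finitely supported vector. Since $X$ is infinite, we can choose the root at distance more than $T+r$ from its support. For a new copy $Q$ put
\[
\chi_Q(x)=\min\big(1,\max(0,(\rho_*-d(x,D_Q))/L)\big).
\]
By Lemma \ref{lem:directed}(3), these functions have supports at mutual distance more than $r$ when $i$ is large. Apply Lemma \ref{lem:IMS} to the partition of unity formed by the $\chi_Q$ and $1-\sum_Q\chi_Q$. The error is at most $\eps\norm\xi^2$, and the pieces belonging to the $\chi_Q$ are controlled by hypothesis. The last piece $\xi'$ is supported at distance more than $T+r$ from the root and from all $D_Q$ with $Q$ new. It remains to show that $\ip{A\xi'}{\xi'}\le(1+\eps)\norm{\xi'}^2$.

For $x\in N_r(\supp\xi')$ let $z(x)\in\Gamma_m$ be the label of $\gamma_x[0,T]$. It has length $T$. Let $x$ and $x'=xs$ be adjacent points of this neighbourhood. We claim that $d(\gamma_x(T),\gamma_{x'}(T))\le2\ell_0+1$. This is clear for a tree edge, and also when the two geodesics of the ladder have met by time $T$. Otherwise take the face $\Pi_j$ with $t_{j-1}\le T<t_j$, the times being measured along the tree geodesic from the top. If $\Pi_j$ lay in a new copy $Q$, the point of that geodesic at time $t_{j-1}$ would belong to $D_Q$. This is excluded, so $|\Pi_j|\le\ell_0$ and the claim follows.

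By Lemma \ref{lem:short} we get $z(x)=sz(x')t$ in $\Gamma_m$ with $|t|\le2\ell_0+1$. Push $\mu(z(x))$ forward to $\Gamma_{m+1}$ and translate it by $x$. The resulting measures $\mu_x$ vary by at most $\eps/(\Lambda r)$ along edges. Each is supported in a ball about $x$ whose radius is independent of $i$. Lemma \ref{lem:IMS} and \eqref{eq:local} give the required bound.

\emph{Step 2. The operator near a new copy.}
By translation it suffices to consider $P=P_{m+1}$. Put $U=N_{\rho_*}(P)$. For $y\in U$ choose a nearest point $\nu(y)\in P$ and a geodesic $\zeta_y$ from $y$ to $\nu(y)$. Let $(\omega,\sigma)$ be $m$-admissible on $X$.

By \eqref{eq:pi}, the $(y,y')$ entry of $\pi_{\omega,\sigma}(a)$ involves the values of $\omega$ on $N_r(y)$, and the values of $\sigma$ on paths of length at most $r$ from $y$ to $y'$. For $y,y'\in U$, such a path together with $\zeta_{y'}$, $[\nu(y'),\nu(y)]$ and $\zeta_y$ forms a loop of length at most $4\rho_*+2r$. This loop lifts to $X_m$. There are finitely many loops of that length in $X_m$ up to translation, and by (b) each is a sum of cycles in old copies. So there is $\rho\ge\rho_*+r$, independent of $i$, such that the value of $\sigma$ on the loop is determined by the restriction $c$ of $\omega$ to $N=N_\rho(P)$. This is our choice of $\rho$.

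Conjugate by the signs $(-1)^{\sigma(\zeta_y)}$, and group the points of $U$ according to the fibres of $\nu$. The compression of $\pi_{\omega,\sigma}(a)$ to $U$ becomes
\[
A_c(\theta),\qquad\theta=\sigma|_P,
\]
where $A_c$ is a block operator on $P$ depending only on $c$. By (b), the same $\omega$ belongs to an $m$-admissible pair with $\sigma|_P=0$. Hence $A_c$ is self-adjoint, and by \eqref{eq:local} it is locally contractive, with parameters independent of $i$ and $c$.

Let $C$ and $b$ be the constants of Proposition \ref{prop:signs} for these parameters and $\eps$. Choose $\kappa<\min(b,1)/2$, and let $\mathcal C$ be the code of Proposition \ref{prop:codes}. For an $(m+1)$-admissible pair we have $c\in\mathcal C$, and $\theta(z)=\ip c{\varphi_{m+1}(z)}$ for $z\in Z_1(P)$. By Step 1 it suffices to arrange that $A_c(\theta)\le1+3\eps$ for all these pairs.

\emph{Step 3. Non-zero codewords.}
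Choose a linear map $c\mapsto\theta_c$ from $\mathcal C$ to $C^1(P)$ uniformly at random. For $c\neq0$ the cochain $\theta_c$ is uniformly distributed. Since $|\mathcal C|e^{-bn}<1$ for large $i$, Proposition \ref{prop:signs} provides a choice with $A_c(\theta_c)\le1+3\eps$ for all $c\ne0$. The map from $M(N)$ to the dual of $\mathcal C$ is onto. So we can choose $\varphi_{m+1}$ with $\ip c{\varphi_{m+1}(z)}=\theta_c(z)$ for all $c\in\mathcal C$ and $z\in Z_1(P)$.

\emph{Step 4. The zero codeword.}
Here $\theta$ is a coboundary, and $A_0$ is the compression of $\pi_{0,0}(a)$ to $U$. This is the image of $a$ in the right regular representation of $\Gamma_{m+1}$. Suppose that $A_0\le1+3\eps$ fails for infinitely many $i$. Proposition \ref{prop:signs}(1) then gives vectors $\xi_i$ supported in $U$ with
\begin{equation}\label{eq:outlier}
\norm{\xi_i}\le1,\qquad\norm{\xi_i(y)}^2\le C/n_i,\qquad\ip{\pi_{0,0}(a)\xi_i}{\xi_i}>(1+\eps)\norm{\xi_i}^2+\eps .
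\end{equation}

For $\gamma\in\Gamma_m$ put $p_i(\gamma)=n_i^{-1}\,\#\{x\in P:x\gamma\in P\}$. Fix $\ell$. For large $i$, a geodesic word for an element $\gamma$ of length $\ell$ is also geodesic in $\Gamma_{m+1}$. By convexity it labels a path in $P$ from each point counted by $p_i(\gamma)$. Lemma \ref{lem:graphs}(4) therefore gives $p_i(\gamma)\le2(2d)^{-\ell}$, while $\sum_{|\gamma|=\ell}p_i(\gamma)\le d^\ell$. Thus
\[
\limsup_i\sum_{|\gamma|=\ell}p_i(\gamma)^2\le2^{1-\ell}.
\]
The matrix coefficient at $\gamma$ of any two scalar components of $\xi_i$ has modulus at most
\[
\frac C{n_i}\,\#\{y\in U:y\gamma\in U\}\le C\sum_{|h|,|h'|\le\rho_*}p_i(h\gamma h').
\]
Pass to a subsequence along which all these coefficients converge pointwise. The limits are the matrix coefficients of finitely many vectors generating a unitary representation of $\Gamma_m$, and they lie in $\ell^2(\Gamma_m)$. This representation is therefore weakly contained in the regular one \cite{CHH}. The image of $a$ in the regular representation of $\Gamma_m$ has norm at most $1$, by \eqref{eq:norm} for the pair $(0,0)$. This contradicts \eqref{eq:outlier} in the limit.
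\end{proof}

\section{The Baum-Connes conjecture for the limit}\label{sec:BC}

Each $H_m$ is an extension of a torsion-free hyperbolic group by an abelian group. Both of these satisfy the Baum-Connes conjecture with coefficients \cite{La,HK}. By the extension theorem \cite{CE,Oy}, so does $H_m$. We now choose the stages so that the conjecture without coefficients survives in the limit. The argument is a diagonal version of the transfer in \cite{AFS}.

By a \emph{rational matrix} we mean a square matrix over $\QQ(\sqrt{-1})[H_0]$. Let $A$ be a $\mathrm C^*$-algebra in which $\CC[H_0]$ has dense image. Every class in $\K_1(A)$ is represented by a rational matrix which is invertible in $A$. The group $\K_0(A)$ is generated by the positive spectral projections of the self-adjoint rational matrices which are invertible in $A$. Two such matrices define the same class, up to a specified multiple of $[1]$ in degree $0$, exactly when suitable stabilisations are joined by a path of invertible matrices. In degree $0$ the path is to be self-adjoint.

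The path can be taken piecewise linear with rational vertices. After subdividing it, we find for each segment $[b,b']$ a rational matrix $c$ such that
\begin{equation}\label{eq:certificate}
1-bc,\quad1-cb,\quad1-b'c,\quad1-cb'
\end{equation}
have norm less than $1/2$. We call the finite list of all the matrices \eqref{eq:certificate} a \emph{certificate}. The same path proves the same equality in any other such algebra in which the members of the certificate have norm less than $1$. Invertibility of a single matrix is certified in the same way.

The functor $\Ktop_*$ and the maximal assembly map $\mu_{\max}$ are natural for arbitrary group homomorphisms \cite{MV}. Enumerate the rational matrices as $a_1,a_2,\dots$. Having constructed the stage of length $m$, we choose a finite set $\mathcal S_m\supseteq\mathcal S_{m-1}\cup\{a_1,\dots,a_m\}$ of rational matrices and a finite set $B_m\subseteq H_m$, as follows.
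\begin{itemize}
\item Let $j\le m$, and suppose that $a_j$ is invertible in $C_r^*(H_m)$. Choose $z\in\Ktop_1(H_m)$ with $\mu(z)=[a_j]$, and a rational matrix $a'$ representing $\mu_{\max}(z)$. Include in $\mathcal S_m$ a certificate for the equality $[a_j]=[a']$ in $\K_1(C_r^*(H_m))$. If $a_j$ is self-adjoint, do the same in degree $0$.
\item For each $a\in\mathcal S_m$ choose a finitely supported unit vector $\xi$ over $H_m$ with $\norm{a\xi}\ge\norm a_m-2^{-m}$. Include in $B_m$ the support of $\xi$ and its translates by the support of $a$.
\item Include in $B_m$ the image of $B_{m-1}$, the ball of radius $m$, and the image of $M(N_m)$.
\end{itemize}
Now apply Theorem \ref{thm:norm} with $\mathcal S_m$, $B_m$ and $\eps_0=2^{-m-1}$. Denote the code at level $m$ by $\mathcal C_m$ and its dimension by $k_m$. We take $i_{m+1}$ so large that $k_{m+1}\ge k_m+m$. Put
\[
H=\varinjlim H_m .
\]
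This is a finitely generated group, and $H_m\to H$ is injective on $B_m$. Write $\norm\cdot_\infty$ for the norm of $C_r^*(H)$. A finitely supported vector over $H$, together with finitely many of its translates, lifts to $H_m$ for large $m$. Hence $\norm a_\infty\le\liminf_m\norm a_m$. Combining this with Theorem \ref{thm:norm} and the choice of $B_m$, we obtain
\begin{equation}\label{eq:limitnorm}
\big|\norm a_\infty-\norm a_m\big|\le2^{-m}\qquad\text{for all }a\in\mathcal S_m .
\end{equation}
In particular $\norm a_m\to\norm a_\infty$ for every rational matrix $a$.

\begin{thm}\label{thm:BC}
The group $H$ satisfies the Baum-Connes conjecture.
\end{thm}

\begin{proof}
Let $a_j$ be invertible in $C_r^*(H)$. By convergence of the norms, it is invertible in $C_r^*(H_m)$ for some $m\ge j$. Let $z$ and $a'$ be as chosen at stage $m$. By \eqref{eq:limitnorm}, their certificate proves $[a_j]=[a']$ over $C_r^*(H)$ as well. By naturality, $[a']$ is the assembly of the image of $z$ in $\Ktop_*(H)$. The same argument applies in degree $0$, so $\mu$ is surjective.

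Let $z\in\Ktop_*(H)$ with $\mu(z)=0$. The class $z$ lies in the equivariant $\K$-homology of some Rips complex of $H$. For large $m$, the kernel of $H_m\to H$ acts freely on the Rips complex of $H_m$ with the same parameter, and the quotient is the Rips complex of $H$. The two equivariant $\K$-homology groups are then isomorphic. So $z$ is the image of a class $z_m\in\Ktop_*(H_m)$.

Represent $\mu_{\max}(z_m)$ by a rational matrix, up to a multiple of $[1]$ in degree $0$. There is a certificate for the vanishing of this class over $C_r^*(H)$. By convergence of the norms, it proves the vanishing over $C_r^*(H_{m'})$ for large $m'$. Since $H_{m'}$ satisfies the conjecture, the image of $z_m$ in $\Ktop_*(H_{m'})$ is zero. Hence $z=0$.
\end{proof}

\section{Applications}\label{sec:appl}

Let $\Gamma$ and $X$ be the group and the graph given by all the indices $i_m$. Then $H=\hat H(X)/J$, where $J$ is spanned by the relations of all levels. It is an extension of $\Gamma$ by $V=M(X)/\sum_QR_Q$, and we write $\Omega\subseteq E^X$ for the dual of $V$. Formula \eqref{eq:norm} and the trace formula following it remain valid, with the pairs that are admissible at all levels.

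The map $V_m\to V$ is injective on the image of $M(N_m)$. So by Proposition \ref{prop:codes}(3), pulling back to $N_m$ maps $\Omega$ onto $\mathcal C_m$. Call a copy $P$ \emph{complete} for $\omega\in\Omega$ if $\omega|_P=w_P$. Proposition \ref{prop:codes}(1) has two consequences.
\begin{itemize}
\item A copy $P$ of level $m$ is complete for $\omega$ exactly when its codeword is the distinguished one, which we denote by $\tilde w_P$. This event has Haar measure $2^{-k_m}$.
\item If $P$ is not complete for $\omega$, then $\omega$ is valid at no more than $n_P/20$ vertices of $P$.
\end{itemize}

\subsection{A spectral gap}

For $\omega,\omega'\in\Omega$ let $\mathcal G(\omega,\omega')$ be the subgraph of $X$ which contains the edge $\{x,xs\}$ exactly when
\[
s\in\mathcal L(\omega(x))\cap\mathcal L(\omega'(x))\quad\text{and}\quad s^{-1}\in\mathcal L(\omega(xs))\cap\mathcal L(\omega'(xs)).
\]
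Its degrees are at most $d$. A copy which is complete for both $\omega$ and $\omega'$ is a connected component of it. Let $\psi_P$ be the positive unit eigenvector of the adjacency operator of a copy $P$.

\begin{lemma}\label{lem:gap}
Let $\theta\in C^1(X)$ vanish on $Z_1(P)$ for each copy $P$ which is complete for both $\omega$ and $\omega'$. Let $T$ be the adjacency operator of $\mathcal G(\omega,\omega')$ with signs $(-1)^\theta$. Then the spectrum of $T$ misses the interval $(1000,d-1)$. The diagonal entry at $x$ of the spectral projection for $[d-1,\infty)$ is $\psi_P(x)^2$ if $x$ lies in such a copy $P$, and is $0$ otherwise.
\end{lemma}

\begin{proof}
On each of these copies we can conjugate the signs away and apply Lemma \ref{lem:graphs}(1). It remains to bound the unsigned adjacency operator of the rest of the graph. Fix a root. The tree edges form a forest of degree at most $d$, so they contribute at most $2\sqrt d$ to the norm. Any other edge $e$ lies in a copy $P(e)$ which is incomplete for $\omega$ or for $\omega'$. Its endpoints lie in $D_{P(e)}$ and are valid for both. By Lemma \ref{lem:directed}(1), these edges form a disjoint union of subgraphs of copies $P$, each with at most $n_P/20$ vertices. By Lemma \ref{lem:graphs}(1) they contribute at most $d/20+2\sqrt d$. The total is at most $900$.
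\end{proof}

For $s\in S^\pm$ let $f_s\in\CC[E]$ be the projection whose Fourier transform is the indicator function of $\{v\in E:s\in\mathcal L(v)\}$. Put $b_s=f_su_sf_{s^{-1}}$, so that $b_s^*=b_{s^{-1}}$. By \eqref{eq:pi},
\[
(\pi_{\omega,\sigma}(b_s)\xi)(x)=(-1)^{\sigma([x,xs])}\xi(xs)
\]
if $s\in\mathcal L(\omega(x))$ and $s^{-1}\in\mathcal L(\omega(xs))$, and the left side is zero otherwise.

We will use L\"uck's theorem \cite{Lu}, by which the canonical trace takes only rational values on the image of the assembly map.

\subsection{The direct product}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Let $G\subseteq H\times H$ consist of the pairs with the same image in $\Gamma$. It is an extension of $\Gamma$ by $V\times V$, and
\[
T=\sum_{s\in S^\pm}b_s\otimes b_s
\]
is a self-adjoint element of $\CC[G]$. Let $(\omega,\sigma)$ and $(\omega',\sigma')$ be admissible. In the representation of $G$ induced from $(\omega,\omega')$, the element $T$ acts as the adjacency operator of $\mathcal G(\omega,\omega')$ with signs $(-1)^{\sigma+\sigma'}$. If $P$ is complete for both, then
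\[
\sigma(z)=\ip{\tilde w_P}{\varphi_P(z)}=\sigma'(z)\qquad\text{for all }z\in Z_1(P).
\]
So the signs cancel on the cycles of $P$, and Lemma \ref{lem:gap} applies. Hence the spectral projection $p$ of $T$ for $[d-1,\infty)$ belongs to $C_r^*(G)\subseteq C_r^*(H\times H)$.

The copies of level $m$ through the identity correspond to the vertices of $\Theta_{i_m}$, so the numbers $\psi_P(1)^2$ add up to $1$ over these copies. Each of them is complete for both $\omega$ and $\omega'$ with probability $4^{-k_m}$. Integrating over $\Omega\times\Omega$, we find
\[
\tau(p)=\sum_{m\ge1}4^{-k_m}.
\]
This number is irrational because $k_{m+1}-k_m\to\infty$. By L\"uck's theorem, no non-zero multiple of $[p]$ lies in the image of the assembly map.
\end{proof}

\subsection{The K\"unneth formula}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
Put $A=C_r^*(H)$. By Theorem \ref{thm:BC} and L\"uck's theorem, $\tau(\K_0(A))\subseteq\QQ$. So $\tau\otimes\tau$ is rational on $\alpha(\K_0(A)\otimes\K_0(A))$. The product of two classes in $\K_1(A)$ is the image of the Bott class under a homomorphism from $C(\mathbb T^2)$ to a matrix algebra over $A\otimes A$, and every trace vanishes on the Bott class. Thus $\tau\otimes\tau$ is rational on the degree zero part of the image of $\alpha$. It follows that no non-zero multiple of $[p]$ lies in this image. Since $\Tor$ is a torsion group, there can be no exact sequence \eqref{eq:kunneth}.
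\end{proof}

\subsection{A central extension}

\begin{proof}[Proof of Theorem \ref{thm:main}(4)]
By (b) there is a $\Gamma$-invariant linear map $\chi:Z_1(X)\to\FF_2$ with $\chi(z)=\ip{\tilde w_P}{\varphi_P(z)}$ for $z\in Z_1(P)$. Put
\[
H^\sharp=(\hat H(X)\times\FF_2)\big/\{((u,z),\chi(z)):(u,z)\in J\}.
\]
This is a central extension of $H$ by $\ZZ/2\ZZ$. Let $t$ generate its kernel.

The preimage of $V$ in $H^\sharp$ is abelian. Its characters with $t\mapsto-1$ make up half of the dual group. They are given by the pairs $(\omega,\sigma)$ with $\omega\in\Omega$ and
\[
\sigma(z)=\ip\omega{\varphi_P(z)}+\chi(z)\qquad\text{for all copies $P$ and all }z\in Z_1(P).
\]
For such a pair, $\sigma$ vanishes on the cycles of every copy which is complete for $\omega$. Apply Lemma \ref{lem:gap} with $\omega'=\omega$ to the element
\[
\frac{1-t}2\sum_{s\in S^\pm}b_s\in\CC[H^\sharp].
\]
As before, we obtain a projection in $C_r^*(H^\sharp)$. Its trace is $\frac12\sum_m2^{-k_m}$, which is irrational. L\"uck's theorem completes the proof.
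\end{proof}

The last projection lies in the summand $\frac{1-t}2C_r^*(H^\sharp)$, which is the reduced algebra of $H$ twisted by a cocycle with values $\pm1$. So the range of the trace on $\K$-theory is rational for $C_r^*(H)$, but not for one of its twists of order two.

\end{document}
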